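# The Griffiths–Harris degree conjecture and the integral Hodge conjecture for Fano hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the degree of every curve on a very general hypersurface of degree $d\ge 6$ in $\mathbb P^4$ is divisible by $d$, and that the Abel–Jacobi map of such a hypersurface is zero. Griffiths and Harris conjectured both statements in 1985. We prove the analogous theorem in every odd dimension, in the optimal range of degrees. This determines exactly which very general hypersurfaces of odd dimension satisfy the integral Hodge conjecture. In particular, that conjecture fails for many Fano hypersurfaces, including very general quartic fivefolds and cubic ninefolds.

## 1. Introduction

Let $X\subset\mathbb P^{m+1}_{\mathbb C}$ be a smooth hypersurface of degree $d$. For $2k<m$, the degree identifies $H_{2k}(X,\mathbb Z)$ with $\mathbb Z$, and every class in this group is a Hodge class. Linear sections give the multiples of $d$. The integral Hodge conjecture for $k$-cycles asks for an algebraic $k$-cycle of degree one.

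### Previous results

**Low degree.** The known results are positive. Pan [Pan] proved that $\mathrm{CH}_2(X)=\mathbb Z$, generated by a plane, when $m+1\ge d(2d^2+1)/3$ and the variety of lines is smooth. Recent preprints of Hu–Wu [HW] and Tian–Xu [TX] settle Voisin's questions on one-cycles on rationally connected varieties, one of which motivated Pan's work. For cycles of higher dimension, Voisin [V2, Remark 5.3] notes that the algebraicity of the degree-one class is unknown for general Fano hypersurfaces, already for quartic and quintic fivefolds.

**High degree.** Griffiths and Harris [GH] conjectured that on a very general $X\subset\mathbb P^4$ of degree $d\ge6$, every curve has degree divisible by $d$ and the Abel–Jacobi map is zero. The best results were the following.

* Green and Voisin proved that the Abel–Jacobi map has torsion image ([Gr], [V1, Chapter 7]).
* Wu [Wu] proved that every curve has degree at least $d$. Chen, Church and Zhao [CCZ] proved the analogous bound for complete intersections of large multidegree.
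* Kollár [Ko] proved partial divisibility for certain $d$, disproving the integral Hodge conjecture in those degrees.
* Paulsen [Pau] proved the degree conjecture for a set of degrees of density about $1.6\%$, the smallest being $5005$. He also obtained analogues in higher dimension. His results cover no prime degree and no Fano hypersurface.

### New results

For $X$ smooth and projective of dimension $2k+1$, write
$$\mathrm{AJ}:\mathrm{CH}_k(X)_{\rm hom}\longrightarrow \frac{H^{2k+1}(X,\mathbb C)}{F^{k+1}+H^{2k+1}(X,\mathbb Z)}$$
for the Abel–Jacobi map.

**Theorem A.** *Let $k\ge1$ and $d\ge 2+4/k$. Let $X\subset\mathbb P^{2k+2}_{\mathbb C}$ be a hypersurface of degree $d$ whose coefficients are algebraically independent over $\mathbb Q$. Then every $k$-dimensional subvariety of $X$ has degree divisible by $d$, and $\mathrm{AJ}=0$.*

The case $k=1$ gives the two conjectures of Griffiths and Harris stated above. The case $k=2$ answers Voisin's question negatively for quartic and quintic fivefolds.

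The bound on $d$ is optimal. If $d<2+4/k$, then either $d\le2$ or $\binom{d+k}{k}\le(k+1)(k+2)$, and in both cases $X$ contains a $k$-plane [DM]. Its even cohomology is then generated by linear subspaces and linear sections. We obtain a complete classification.

**Corollary.** *A very general hypersurface of degree $d$ and odd dimension $m\ge3$ satisfies the integral Hodge conjecture if and only if $d\le2$ or*
$$(m,d)\in\{(3,3),\,(3,4),\,(3,5),\,(5,3),\,(7,3)\}.$$

Theorem A follows from the Green–Voisin theorem and the next result.

**Theorem B.** *Let $X$ be a very general complete intersection of dimension $m=2k+1\ge3$ and degree $D$. Assume that*
$$H^{q,m-q}(X)\ne0\quad\text{for some } q\ge k+2. \tag{H}$$

1. *The image of $\mathrm{AJ}$ is torsion-free.*
2. *Let $\lambda$ be a $k$-dimensional linear section of $X$. If $z$ is a $k$-cycle and $\mathrm{AJ}(Dz-\deg(z)\lambda)$ is torsion, then $D$ divides $\deg z$.*

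Here "very general" means outside a countable union of locally closed analytic subsets of positive codimension, specified in §2. Part 1 also applies when $\mathrm{AJ}\neq 0$, for example to quintic threefolds.

A degeneration argument gives results further below the middle dimension.

**Theorem C.** *Let $k\ge1$, $t\ge0$ and $f\ge2+4/k$ be integers, and let $\ell\ge2$ divide $f$. On a very general hypersurface of degree $f\ell^t$ and dimension $2k+1+3t$, every subvariety of dimension at least $k+t$ has degree divisible by $\ell$.*

Taking $t=1$, the integral Hodge conjecture fails in every even dimension $m\ge12$ for every non-squarefree degree $d\neq4$. Taking $t$ large and then $k$ large, it fails in arbitrarily many codimensions on a single Fano hypersurface.

We do not prove the stronger conjecture of [GH] that homological and algebraic equivalence agree for curves on $X\subset\mathbb P^4$.

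### The method

To a cycle $z$ as in Theorem B(2) and a prime $p$, we attach a class $e(z)$ in the cohomology of the pair (projective space, $X$) with coefficients in $\mathbb Q_p/\mathbb Z_p$. It controls both the Abel–Jacobi invariant and the degree modulo $D$. Reduction to an ordinary variety in characteristic $p$ confines the classes of degree-zero cycles to a proper subgroup. Monodromy then forces all the classes to vanish.

Combining ordinary reduction with monodromy is an idea of Bloch and Esnault [BE], who applied it to the coniveau filtration and hence to torsion in Chow groups. A cycle with torsion Abel–Jacobi invariant is not known to be torsion in the Chow group. We avoid that difficulty with a Hartogs-type statement for truncated nearby cycles, Lemma 4.1. It is closely related to the existence of cycle classes in Sato's $p$-adic étale Tate twists [Sa]. The link between Abel–Jacobi invariants and degrees goes back to [GH].

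## 2. Very general complete intersections

Fix $k\ge1$ and a multidegree $(d_1,\dots,d_r)$ satisfying (H). Put
$$m=2k+1,\qquad c=k+1,\qquad P=\mathbb P^{m+r},\qquad D=d_1\cdots d_r .$$
Thus $k$-cycles have codimension $c$, and $2c=m+1$.

Let $B$ be the open subset, in the affine space over $\mathbb Q$ of tuples of equations, that parametrizes smooth complete intersections. Let $\mathcal X\to B$ be the universal family.

### 2.1. Choice of the point

Consider pairs $(S,\mathcal Z)$, where $S\to B$ is an étale morphism of $\mathbb Q$-varieties and $\mathcal Z\subset\mathcal X_S$ is closed. We require $\mathcal X_S\setminus\mathcal Z$ to be the complement of a relative normal crossings divisor in a smooth projective $S$-scheme. The groups $H^m(X_s\setminus Z_s,\mathbb Q)$ then form a local system on $S(\mathbb C)$, and their Hodge filtration varies holomorphically.

Call $b\in B(\mathbb C)$ *very general* if its coordinates are algebraically independent over $\mathbb Q$ and the following holds.

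> **(VG)** For every such pair, every $s\in S(\mathbb C)$ over $b$, and every integer $a$, all parallel transports of a class in $H^m(X_s\setminus Z_s,\mathbb Q)\cap F^a$ remain in $F^a$.

There are countably many pairs, and locally countably many flat rational sections. Such a section lies in $F^a$ either on a proper analytic subset or on the whole universal cover. So the excluded points lie in a countable union of locally closed analytic subsets of positive codimension.

Fix a very general $b$. Put $X=X_b$ and $\Pi=\pi_1(B(\mathbb C),b)$. Let $L=\mathbb Q(b)$, with algebraic closure $\bar L\subset\mathbb C$, and put
$$G=\operatorname{Gal}(\bar L/L),\qquad G^0=\operatorname{Gal}(\bar L/L\bar{\mathbb Q}).$$
We identify étale cohomology over $\bar L$ with singular cohomology. The group $G^0$ surjects onto the profinite completion of $\Pi$. It acts on the cohomology of $X$ and of $(P,X)$ by monodromy.

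### 2.2. Monodromy

**Lemma 2.1.** *Let $p$ be any prime.*

1. *The representations $H^m(X,\mathbb Q)$ and $H^m(X,\mathbb F_p)$ of $\Pi$ are irreducible.*
2. *No nonzero element of $H^m(X,\mathbb Q_p)$ is fixed by a subgroup of finite index in $\Pi$.*
3. *No nonzero element of $H^{m+1}(P,X;\mathbb Q_p/\mathbb Z_p)$ is fixed by $\Pi$.*

*Proof.* Let $W\supset X$ be the smooth $(m+1)$-fold defined by the first $r-1$ equations. Choose a Lefschetz pencil on $W$ containing $X$. Let $\Delta_i\in H_{m+1}(W,X;\mathbb Z)$ be its thimbles, $\delta_i=\partial\Delta_i$ its vanishing cycles, and $\gamma_i\in\Pi$ the corresponding loops.

We use the following facts from Lefschetz theory [La].

* The $\Delta_i$ generate $H_{m+1}(W,X;\mathbb Z)$. Since $H_{m+1}(P,W;\mathbb Z)=0$, they also generate $M:=H_{m+1}(P,X;\mathbb Z)$.
* The $\delta_i$ are conjugate up to sign under $\Pi$.
* The Picard–Lefschetz formula holds: $\gamma_i x=x\pm\langle x,\delta_i\rangle\delta_i$.

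Since $m$ is odd, $\partial:M\to H_m(X,\mathbb Z)$ is surjective. So the $\delta_i$ generate $H_m(X,\mathbb Z)$. This group is free, it is nonzero by (H), and its intersection form is alternating and unimodular. For the first two parts we identify homology with cohomology by Poincaré duality.

(1) Over either field, a nonzero vector pairs nontrivially with some $\delta_i$. An invariant subspace containing the vector therefore contains that $\delta_i$, and hence contains all of them.

(2) We have $\gamma_i^a x=x\pm a\langle x,\delta_i\rangle\delta_i$. A vector fixed by a positive power of each $\gamma_i$ is orthogonal to every $\delta_i$, so it is zero.

(3) For $\Gamma\in M$ we have
$$\gamma_i\Gamma-\Gamma=\pm\langle\partial\Gamma,\delta_i\rangle\Delta_i. \tag{2.1}$$
Indeed, the left side is the tube swept out by $\partial\Gamma$ along $\gamma_i$. It lies over a disc containing only the $i$-th critical value, so it is a multiple of $\Delta_i$. Taking boundaries determines the multiple.

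Each $\delta_i$ is indivisible, because the $\delta_i$ are conjugate up to sign and generate a nonzero free group. By unimodularity and the surjectivity of $\partial$, there is $\Gamma\in M$ with $\langle\partial\Gamma,\delta_i\rangle=1$.

By (2.1), an invariant homomorphism $M\to\mathbb Q_p/\mathbb Z_p$ therefore kills every $\Delta_i$, and so is zero. Finally, $H^{m+1}(P,X;\mathbb Q_p/\mathbb Z_p)=\operatorname{Hom}(M,\mathbb Q_p/\mathbb Z_p)$. ∎

## 3. A torsion invariant of cycles

Fix a prime $p$ and put
$$T=H^m(X,\mathbb Z_p(c)),\qquad V=T[1/p],\qquad E=H^{2c}(P,X;\mathbb Q_p/\mathbb Z_p(c)).$$
Let $C$ be the group of $k$-cycles on $X_{\bar L}$. For $\Lambda=\mathbb Z_p$, $\mathbb Q_p$ or $\mathbb Q_p/\mathbb Z_p$, define
$$H(\Lambda)=\varinjlim_Z H^m(X\setminus Z,\Lambda(c)),\qquad R(\Lambda)=\varinjlim_Z H^{2c}(P,X\setminus Z;\Lambda(c)).$$
Here $Z$ runs over the closed subsets of $X_{\bar L}$ of pure dimension $k$. Relative cohomology is the cohomology of the mapping fibre of restriction, so $G$ acts on both groups.

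Since $H^m(P,\Lambda)=0$, the boundary map embeds $H(\Lambda)$ in $R(\Lambda)$. Likewise $V/T\subset E$, and $H^{2c}(P,X;\mathbb Q_p(c))=V$.

By purity, $H^{2c-1}_Z(X,\Lambda(c))=0$, and $H^{2c}_Z(X,\Lambda(c))$ is the group of $k$-cycles supported on $Z$ with coefficients in $\Lambda$. The triples $(P,X,X\setminus Z)$ therefore give a $G$-equivariant exact sequence
$$0\to H^{2c}(P,X;\Lambda(c))\to R(\Lambda)\xrightarrow{\ \mathrm{res}\ }C\otimes\Lambda\to H^{2c+1}(P,X;\Lambda(c)). \tag{3.1}$$
For $\Lambda=\mathbb Z_p$, the last group is the cokernel of $H^{2c}(P)\to H^{2c}(X)$, which is $\mathbb Z_p/D\mathbb Z_p$. The last map is then the degree modulo $D$.

**Definition.** A cycle $z\in C$ is *split* if there is $s(z)\in R(\mathbb Q_p)$, fixed by an open subgroup of $G$, with $\operatorname{res}s(z)=z$.

By (3.1) and Lemma 2.1(2), the element $s(z)$ is unique. Split cycles form a $G$-stable subgroup of $C$, on which $s$ is additive and $G$-equivariant. If a nonzero multiple of $z$ is split, then so is $z$.

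Since $z$ has integer coefficients, the image of $s(z)$ in $R(\mathbb Q_p/\mathbb Z_p)$ has residue zero. By (3.1), it is an element
$$e(z)\in E.$$
The map $e$ is additive and $G$-equivariant.

If $z$ is split of degree zero, then it is homologically trivial. So it is the residue of some $\tilde z\in H(\mathbb Z_p)$. In this case $s(z)-\tilde z\in V$, and hence
$$s(z)\in H(\mathbb Q_p),\qquad e(z)=[\,s(z)-\tilde z\,]\in V/T. \tag{3.2}$$

**Lemma 3.1.** *If $z$ is split and $e(z)=0$, then $\deg z\in D\mathbb Z_p$.*

*Proof.* The sequence $R(\mathbb Z_p)\to R(\mathbb Q_p)\to R(\mathbb Q_p/\mathbb Z_p)$ is exact, so $s(z)$ lifts to $R(\mathbb Z_p)$. The lift has residue $z$, because $C\otimes\mathbb Z_p$ is torsion-free. Now apply (3.1). ∎

**Lemma 3.2.** *Let $A\subset P$ be a linear subspace of codimension $c$, defined over $\bar L$ and transverse to $X$. Then $\lambda=[X\cap A]$ is split.*

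*Proof.* Pull back the class of $A$ in $H^{2c}(P,P\setminus A;\mathbb Q_p(c))$ to the pair $(P,X\setminus A)$. The result has residue $\lambda$ and is fixed by the stabilizer of $A$. ∎

**Lemma 3.3.** *Let $z\in C$ have degree zero, and suppose that $\mathrm{AJ}(z)$ is torsion. Then $z$ is split for every $p$. If moreover $e(z)=0$ for every $p$, then $\mathrm{AJ}(z)=0$.*

*Proof.* Let $Z$ be the support of $z$. Choose classes
$$\tilde z\in H^m(X\setminus Z,\mathbb Z),\qquad z_F\in F^cH^m(X\setminus Z,\mathbb C)$$
with residue $z$. By the description of the Abel–Jacobi map in terms of extensions of mixed Hodge structures [Ja, §9], the difference $\tilde z-z_F\in H^m(X,\mathbb C)$ represents $\pm\mathrm{AJ}(z)$.

Since $\mathrm{AJ}(z)$ is torsion, we may change $z_F$ by an element of $F^cH^m(X,\mathbb C)$ so that
$$v:=\tilde z-z_F\in H^m(X,\mathbb Q).$$
Then $z_F$ is rational. It is the only rational class in $F^c$ with residue $z$, because $F^c\cap\overline{F^c}=0$ in $H^m(X,\mathbb C)$.

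Let $L'/L$ be a finite extension over which all components of $Z$ are defined. By resolution of singularities, $Z$ spreads out to a pair $(S,\mathcal Z)$ as in §2.1, with $\mathbb Q(S)=L'$. After shrinking $S$, the residue is a map of local systems with constant target.

By (VG), every monodromy translate of $z_F$ is a rational class in $F^c$ with residue $z$. Hence $z_F$ is monodromy invariant. Its image in $H^m(X\setminus Z,\mathbb Q_p(c))$ is therefore fixed by
$$N=\operatorname{Gal}(\bar L/L'\bar{\mathbb Q}).$$

The group $N$ is open in $G^0$ and normal in $\operatorname{Gal}(\bar L/L')$. For $g$ in the latter group, $gz_F-z_F$ is thus an $N$-invariant element of $V$. It vanishes by Lemma 2.1(2). So $z$ is split, with $s(z)=z_F$.

By (3.2), $e(z)=-[v]\in V/T$. If this vanishes for every $p$, then $v$ is integral, and $\mathrm{AJ}(z)=0$. ∎

## 4. The constraint from ordinary reduction

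The goal of this section is Proposition 4.3, which holds for every prime $p$, including those dividing $D$.

### 4.1. A model of $X$

A smooth proper variety $Y$ over a perfect field of characteristic $p$ is *ordinary* if $H^i(Y,d\Omega_Y^a)=0$ for all $i$ and $a$. Illusie [Il] proved that the ordinary complete intersections of a given dimension and multidegree form a nonempty open subset of the parameter space, in every characteristic.

Choose a smooth ordinary complete intersection of our dimension and multidegree over a finite field $\kappa$ of characteristic $p$. Lift its coefficients to elements of the Witt ring $W(\kappa)$ that are algebraically independent over $\mathbb Q$. This is possible because each residue class is uncountable.

The lifted coefficients define an embedding $L\hookrightarrow K:=W(\kappa)[1/p]$ and a smooth projective model $\mathscr X$ of $X_K$. Let $Y$ be its geometric special fibre.

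Extend the embedding to $\bar L\hookrightarrow\bar K$. This gives a continuous homomorphism $\operatorname{Gal}(\bar K/K)\to G$. It also identifies étale cohomology over $\bar L$ and over $\bar K$, compatibly with the Galois actions.

Let $u:X_{\bar K}\to\mathscr X_{\mathcal O_{\bar K}}$ and $\iota:Y\to\mathscr X_{\mathcal O_{\bar K}}$ be the inclusions. The complex of nearby cycles and its cohomology sheaves are
$$\Psi_\nu=\iota^*Ru_*(\mathbb Z/p^\nu),\qquad \Psi_\nu^q=\mathcal H^q(\Psi_\nu).$$
The sheaf $\Psi^q_\nu(q)$ is the filtered colimit, over finite extensions $K'/K$, of the pullbacks to $Y$ of the analogous sheaves $M^q_{\nu,K'}$ for $\mathscr X_{\mathcal O_{K'}}$.

We use two results of Bloch and Kato.

**(BK1)** [BK, Theorem 1.4 and Corollary 1.4.1]. The sheaves $M^q_{\nu,K'}$ are locally generated by symbols. The sheaf $M^q_{1,K'}$ has a finite filtration whose graded pieces are finite direct sums of sheaves of the forms $\Omega^a$, $d\Omega^a$ and $\Omega^a_{\log}$ on the special fibre.

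**(BK2)** [BK, §§7–9]. Since $Y$ is ordinary, there are Galois-equivariant isomorphisms
$$H^i(Y,\Psi^q_\nu(q))\cong H^i(Y,W_\nu\Omega^q_{Y,\log})$$
for all $i,q,\nu$. Moreover, $\dim_{\mathbb F_p}H^i(Y,\Omega^q_{Y,\log})=h^i(Y,\Omega^q_Y)$.

In particular, inertia acts trivially on $H^i(Y,\Psi^q_\nu(q))$.

Generation by symbols shows that $\Psi^q_\nu\to\Psi^q_1$ is surjective for every $q$. Hence we have exact sequences
$$0\to\Psi^q_{\nu-1}\to\Psi^q_\nu\to\Psi^q_1\to0. \tag{4.1}$$

### 4.2. Extension across codimension $c$

**Lemma 4.1.** *Let $Z_0\subset Y$ be closed of codimension at least $c$. Then restriction gives an isomorphism*
$$H^m(Y,\tau_{>c}\Psi_\nu)\xrightarrow{\ \sim\ }H^m(Y\setminus Z_0,\tau_{>c}\Psi_\nu).$$

*Proof.* Consider the étale sheaves $\mathcal F$ on $Y$ such that
$$H^i_{Z_0}(Y,\mathcal F)=0\quad\text{for all } i<c. \tag{4.2}$$
This class is closed under extensions, kernels of surjections and filtered colimits.

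It contains all vector bundles, by the depth criterion for local cohomology on the smooth variety $Y$. It also contains $d\Omega^a$ and the sheaf $\Omega^a_{\rm cl}$ of closed forms, because their Frobenius pushforwards are vector bundles. The Cartier operator $\mathsf C$ gives an exact sequence of étale sheaves
$$0\to\Omega^a_{\log}\to\Omega^a_{\rm cl}\xrightarrow{1-\mathsf C}\Omega^a\to0,$$
so the class contains $\Omega^a_{\log}$. By (BK1) and (4.1), every $\Psi^q_\nu$ satisfies (4.2).

In the spectral sequence computing $H^*_{Z_0}(Y,\tau_{>c}\Psi_\nu)$, a nonzero term $H^i_{Z_0}(Y,\Psi^q_\nu)$ must therefore have $i\ge c$ and $q\ge c+1$. Consequently
$$H^a_{Z_0}(Y,\tau_{>c}\Psi_\nu)=0\quad\text{for } a\le 2c=m+1.$$
The localization sequence proves the lemma. ∎

Put
$$Q_\nu=H^m(Y,\tau_{>c}\Psi_\nu)(c),\qquad Q=\bigl(\varprojlim_\nu Q_\nu\bigr)/\text{torsion}.$$
Proper base change gives $H^*(X_{\bar K},\mathbb Z/p^\nu)=H^*(Y,\Psi_\nu)$. Truncation therefore defines a Galois-equivariant map $\rho:T\to Q$.

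**Lemma 4.2.** *The map $\rho$ is surjective, and $Q$ is a nonzero free $\mathbb Z_p$-module. No nonzero vector of $Q[1/p]$ is fixed by an open subgroup of $\operatorname{Gal}(\bar K/K)$.*

*Proof.* Let $\beta$ be the sum of the Betti numbers of $X$. The integral cohomology of $X$ is torsion-free. The Hodge numbers of a smooth complete intersection do not depend on the characteristic [De]. So (BK2) and (4.1) give
$$\operatorname{length}H^i(Y,\Psi^q_\nu)\le\nu\,h^{q,i}(X).$$
It follows that
$$
\begin{aligned}
\nu\beta&=\operatorname{length}H^*(Y,\Psi_\nu)\\
&\le\operatorname{length}H^*(Y,\tau_{\le c}\Psi_\nu)+\operatorname{length}H^*(Y,\tau_{>c}\Psi_\nu)\\
&\le\sum_{i,q}\operatorname{length}H^i(Y,\Psi^q_\nu)\ \le\ \nu\beta .
\end{aligned}
$$
All three inequalities are therefore equalities.

Equality in the first shows that the connecting maps of the truncation triangle vanish. So $T/p^\nu T\to Q_\nu$ is surjective.

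Equality in the second shows that the spectral sequence of $\tau_{>c}\Psi_\nu$ degenerates. So $Q_\nu$ has a Galois-stable filtration with graded pieces
$$H^{m-q}(Y,\Psi^q_\nu)(c),\qquad c<q\le m. \tag{4.3}$$

Equality in the third gives $\operatorname{length}Q_\nu=\nu\sum_{q>c}h^{q,m-q}(X)$. By (H), this tends to infinity with $\nu$.

All the groups involved are finite, so surjectivity passes to the limit. Thus $\varprojlim Q_\nu$ is a quotient of $T$ that surjects onto each $Q_\nu$. It has positive rank, which proves the first two assertions.

Let $\chi$ be the $p$-adic cyclotomic character. By (BK2), an element $g$ of inertia acts on (4.3) as the scalar $\chi(g)^{c-q}$. Hence the operator
$$\prod_{q=c+1}^{m}\bigl(g-\chi(g)^{c-q}\bigr)$$
annihilates every $Q_\nu$, and so annihilates $Q$.

Every open subgroup contains an inertia element $g$ such that $\chi(g)$ has infinite order. A vector fixed by this $g$ is killed by the nonzero scalar $\prod_{q}(1-\chi(g)^{c-q})$, so it is zero. ∎

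**Proposition 4.3.** *If $z$ is a split cycle of degree zero, then $e(z)$ lies in the kernel of the map $V/T\to Q[1/p]/Q$ induced by $\rho$.*

*Proof.* Choose $Z$ so that the classes $s(z)$ and $\tilde z$ of (3.2) are defined on $X\setminus Z$. Choose a finite extension $K'/K$ such that $Z$ is defined over $K'$ and $\operatorname{Gal}(\bar K/K')$ fixes $s(z)$.

The closure of $Z$ in $\mathscr X_{\mathcal O_{K'}}$ is flat over $\mathcal O_{K'}$. Its geometric special fibre $Z_0$ therefore has dimension $k$, and so has codimension $c$ in $Y$.

The complement of this closure has geometric generic fibre $(X\setminus Z)_{\bar K}$ and geometric special fibre $Y\setminus Z_0$. Restricting $Ru_*(\mathbb Z/p^\nu)$ from this complement to its special fibre requires no properness. It gives the first map in
$$H^m((X\setminus Z)_{\bar K},\mathbb Z/p^\nu)\to H^m(Y\setminus Z_0,\Psi_\nu)\to H^m(Y\setminus Z_0,\tau_{>c}\Psi_\nu).$$
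By Lemma 4.1, the last group is $H^m(Y,\tau_{>c}\Psi_\nu)$.

Twisting by $c$ and passing to the limit, we obtain a $\operatorname{Gal}(\bar K/K')$-equivariant map
$$\rho_Z:H^m(X\setminus Z,\mathbb Z_p(c))\to Q$$
whose restriction to $T$ is $\rho$.

The vector $\rho_Z(s(z))\in Q[1/p]$ is fixed by an open subgroup, so it vanishes by Lemma 4.2. Therefore
$$\rho\bigl(s(z)-\tilde z\bigr)=-\rho_Z(\tilde z)\in Q.$$
By (3.2), this is the assertion. ∎

## 5. Proofs of Theorems A and B

**Proposition 5.1.** *For every prime $p$ and every split cycle $z$, we have $e(z)=0$.*

*Proof.* Let $I\subset V/T$ be the image under $e$ of the split cycles of degree zero. It is a $G$-stable subgroup. Its $p$-torsion $I[p]$ is therefore a $\Pi$-stable subspace of
$$p^{-1}T/T\cong H^m(X,\mathbb F_p).$$
By Proposition 4.3 and Lemma 4.2, $I[p]$ lies in the kernel of the surjection $p^{-1}T/T\to p^{-1}Q/Q$, whose target is nonzero. So $I[p]$ is a proper subspace, and it vanishes by Lemma 2.1(1). Since $I$ is a $p$-primary torsion group, $I=0$.

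Now let $z$ be any split cycle. For each $g\in G$, the cycle $gz-z$ is split of degree zero. Hence
$$g\,e(z)-e(z)=e(gz-z)=0.$$
So $e(z)\in E$ is fixed by $G$, and it vanishes by Lemma 2.1(3). ∎

**Proof of Theorem B.** We first recall Griffiths' argument that $\mathrm{AJ}$ vanishes on algebraically trivial cycles. The subspace $H^m(X,\mathbb Q)\cap F^k$ is $\Pi$-stable by (VG), and it is proper by (H) and Hodge symmetry. So it is zero by Lemma 2.1(1).

A family of $k$-cycles parametrized by a smooth projective curve $\Sigma$ induces a map $H^1(\Sigma,\mathbb Q)\to H^m(X,\mathbb Q)$ with image in $F^k$. This map is therefore zero. So is the induced map from the Jacobian of $\Sigma$ to the intermediate Jacobian of $X$.

Every cycle on $X_{\mathbb C}$ is algebraically equivalent to one defined over $\bar L$, because every connected component of the Hilbert scheme has an $\bar L$-point. It therefore suffices to consider cycles in $C$.

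(1) Suppose that $\deg z=0$ and $\mathrm{AJ}(z)$ is torsion. By Lemma 3.3, $z$ is split for every $p$. By Proposition 5.1, $e(z)=0$ for every $p$. By Lemma 3.3 again, $\mathrm{AJ}(z)=0$.

(2) Fix $p$. The cycle $Dz-\deg(z)\lambda$ is split by Lemma 3.3, and $\lambda$ is split by Lemma 3.2. Hence $Dz$ is split, and so is $z$. Proposition 5.1 and Lemma 3.1 give $\deg z\in D\mathbb Z_p$. Since $p$ is arbitrary, $D$ divides $\deg z$. ∎

**Proof of Theorem A.** By Griffiths' residue theorem, $H^{k+2,k-1}(X)$ is the piece of degree $kd-(2k+3)$ of the Jacobian ring. Since $d\ge2+4/k$, this degree lies between $1$ and the socle degree $(2k+3)(d-2)$. So the piece is nonzero, and (H) holds.

The Green–Voisin theorem ([Gr], [V1, Chapter 7]) states that $\mathrm{AJ}$ has torsion image for a very general hypersurface of degree $d\ge2+4/k$ in $\mathbb P^{2k+2}$. Together with Theorem B, it proves both conclusions of Theorem A for a dense set of parameters $b$ with algebraically independent coordinates.

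Any two parameters with algebraically independent coordinates are conjugate under $\operatorname{Aut}(\mathbb C)$. The statement about degrees is invariant under conjugation, so it holds for all of them.

Finally, a homologically trivial cycle on any such hypersurface spreads out over a variety $S$ that is smooth over $B$. Its normal function is continuous and vanishes on a dense subset of $S(\mathbb C)$. Hence it vanishes identically. ∎

## 6. Proof of Theorem C

We use Kollár's specialization principle [Ko]. A subvariety of a very general hypersurface specializes to a cycle of the same dimension and degree on any hypersurface of that degree, however singular. It therefore suffices to find one hypersurface with the required divisibility.

The case $t=0$ follows from Theorem A by taking linear sections of subvarieties. The following lemma supplies the induction step.

**Lemma 6.1.** *Let $\ell\ge2$, $\delta\ge3$ and $n\ge1$. Let $X_1=\{g(x)=0\}\subset\mathbb P^N$ be a hypersurface of degree $\delta$ on which every subvariety of dimension at least $n$ has degree divisible by $\ell$. Then there is a hypersurface $X_2\subset\mathbb P^{N+3}$ of degree $\delta\ell$ on which every subvariety of dimension at least $n+1$ has degree divisible by $\ell$.*

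*Proof.* Let
$$S=\{\Phi(y,a_0,a_1,a_2)=0\}\subset\mathbb P(\delta,1,1,1)$$
be a very general surface of weighted degree $\delta\ell$, with $\Phi$ monic in $y$. Projection to the $a$-coordinates is a finite map $S\to\mathbb P^2$ of degree $\ell$. Let $\xi$ be the pullback of the class of a line.

We apply the Noether–Lefschetz theorem of Ravindra and Srinivas [RS]. If $W$ is a normal projective threefold, $\mathcal L$ is very ample and $\omega_W\otimes\mathcal L$ is globally generated, then restriction identifies the class group of $W$ with that of a very general member of $|\mathcal L|$.

Here $\omega_W\otimes\mathcal L=\mathcal O(\delta\ell-\delta-3)$, which is globally generated because $\delta\ell-\delta-3\ge0$. So $\operatorname{Cl}(S)=\mathbb Z\xi$. Since $\xi^2=\ell$, every one-cycle on $S$ has $\xi$-degree divisible by $\ell$.

Define
$$X_2=\{\Phi(g(x),a_0,a_1,a_2)=0\}\subset\mathbb P^{N+3}.$$
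Set-theoretically, $X_2\cap\{a_0=a_1=a_2=0\}=X_1$.

Let $Z\subset X_2$ be a subvariety of dimension $i\ge n+1$. If $Z\subset X_1$, we are done. Otherwise $(x,a)\mapsto(g(x):a)$ defines a rational map $Z\dashrightarrow S$. Choose a resolution $Z'\to Z$ on which it becomes a morphism.

Let $h$ be the hyperplane class. On $Z'$ we have $h=\xi+\Theta$, where $\Theta$ is the fixed divisor of the linear system spanned by $a_0,a_1,a_2$. The support of $\Theta$ maps into $X_1$. Therefore
$$\deg Z=h^i=h^{i-1}\cdot\xi+h^{i-1}\cdot\Theta .$$
By the projection formula, the first term is the $\xi$-degree of a one-cycle on $S$. The second is the degree of an $(i-1)$-cycle on $X_1$. Both are divisible by $\ell$. ∎

## References

[BE] S. Bloch, H. Esnault, *The coniveau filtration and non-divisibility for algebraic cycles*, Math. Ann. 304 (1996).

[BK] S. Bloch, K. Kato, *p-adic étale cohomology*, Publ. Math. IHÉS 63 (1986), 107–152.

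[CCZ] N. Chen, B. Church, J. Zhao, *Curves on complete intersections and measures of irrationality*, arXiv:2406.12101.

[De] P. Deligne, *Cohomologie des intersections complètes*, SGA 7 II, Exposé XI.

[DM] O. Debarre, L. Manivel, *Sur la variété des espaces linéaires contenus dans une intersection complète*, Math. Ann. 312 (1998).

[GH] P. Griffiths, J. Harris, *On the Noether–Lefschetz theorem and some remarks on codimension-two cycles*, Math. Ann. 271 (1985).

[Gr] M. Green, *Griffiths' infinitesimal invariant and the Abel–Jacobi map*, J. Differential Geom. 29 (1989).

[HW] W. Hu, P. Wu, *One-cycles on rationally connected varieties*, arXiv:2612.01264.

[Il] L. Illusie, *Ordinarité des intersections complètes générales*, The Grothendieck Festschrift II, Birkhäuser, 1990.

[Ja] U. Jannsen, *Mixed Motives and Algebraic K-Theory*, Lecture Notes in Math. 1400, 1990.

[Ko] J. Kollár, *Trento examples*, in Classification of Irregular Varieties, Lecture Notes in Math. 1515, 1992.

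[La] K. Lamotke, *The topology of complex projective varieties after S. Lefschetz*, Topology 20 (1981).

[Pan] X. Pan, *2-cycles on higher Fano hypersurfaces*, arXiv:1512.01721.

[Pau] M. Paulsen, *On the degree of algebraic cycles on hypersurfaces*, arXiv:2109.06303.

[RS] G. V. Ravindra, V. Srinivas, *The Noether–Lefschetz theorem for the divisor class group*, J. Algebra 322 (2009).

[Sa] K. Sato, *p-adic étale Tate twists and arithmetic duality*, Ann. Sci. École Norm. Sup. 40 (2007).

[TX] Z. Tian, Z. Xu, *Integral Tate conjecture for one-cycles and local-global principle for rationally connected varieties*, arXiv:2612.03876.

[V1] C. Voisin, *Hodge Theory and Complex Algebraic Geometry II*, Cambridge University Press, 2003.

[V2] C. Voisin, *On the stable birational type of Fano threefolds*, arXiv:2611.14417.

[Wu] X. Wu, *On a conjecture of Griffiths–Harris generalizing the Noether–Lefschetz theorem*, Duke Math. J. 60 (1990).
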